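\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{mainthm}{Theorem}
\newtheorem*{maincor}{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{key}[lem]{Key Lemma}
\newcommand{\RR}{\mathbb R}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\dir}[2]{{\uparrow_{#1}^{#2}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\parbf}[1]{\medskip\noindent\textbf{#1}}

\begin{document}

\title{The soul conjecture for orbit spaces,\\ leaf spaces and polyhedral spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Sharafutdinov retraction of a nonnegatively curved orbit space, leaf space or polyhedral space is a submetry, and that positive curvature on one open set forces the soul to be a point. The soul may lie entirely in the singular set, and its dimension and codimension are arbitrary.
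\end{abstract}

\section*{Introduction}

All Alexandrov spaces below are complete and finite dimensional. We use the following terms.

\begin{itemize}
\item An \emph{orbit space} is the quotient of a complete Riemannian manifold by a closed group of isometries. Complete Riemannian orbifolds are examples.
\item A \emph{leaf space} is the quotient of a complete Riemannian manifold by a singular Riemannian foliation with closed leaves.
\item A \emph{polyhedral space} is a complete length space with a locally finite triangulation by Euclidean simplices.
\item A map is \emph{short} if it is $1$-Lipschitz. It is a \emph{submetry} if it sends each ball onto the ball of the same radius around the image of the center.
\end{itemize}

\begin{mainthm}
Let $X$ be an orbit space, a leaf space or a polyhedral space with curvature $\ge0$ in the sense of Alexandrov. Let $S\subset X$ be a compact convex subset which has no boundary as an Alexandrov space, and let $P\colon X\to S$ be a short retraction. Then $P$ is a submetry, and
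\[
|xy|^2=|xP(x)|^2+|P(x)y|^2\qquad\text{for all }x\in X,\ y\in S.
\]
If $S$ is neither a point nor $X$, then there is a plane of zero curvature at every regular point of $X$.
\end{mainthm}

No curvature assumption is made on the manifold that covers $X$.

Perelman \cite{per91} showed that a nonnegatively curved Alexandrov space which is noncompact, or has nonempty boundary, contains a \emph{soul}. This is a compact convex proper subset without boundary, and there is a short deformation retraction onto it, called the \emph{Sharafutdinov retraction}. Regular points are dense, so the Theorem gives the first part of the next statement. The second part follows from the first by O'Neill's formula.

\begin{maincor}
Let $X$ be as in the Theorem, and either noncompact or with nonempty boundary. Then the Sharafutdinov retraction is a submetry. If some nonempty open set has curvature $\ge\kappa>0$, then the soul is a point.

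In particular, suppose that a closed manifold has nonnegative sectional curvature, and positive sectional curvature at one point. Then each of its orbit spaces or leaf spaces with nonempty boundary is contractible.
\end{maincor}

For Riemannian manifolds $X$ this is Perelman's solution \cite{per94} of the conjecture of Cheeger and Gromoll. For Alexandrov spaces the two assertions are known as the Submetry Conjecture and the Soul Conjecture; see \cite[0.5 and 0.6]{lr}. The closest earlier results restrict the dimension or the codimension. Souls of dimension one or codimension one are treated in \cite{yam}. Li \cite{li} treated codimension two under a topological regularity assumption, and Rong and Wang \cite{rw} proved the Soul Conjecture in dimension four. The preprint \cite{cdm} claims contractibility for spaces without boundary; the later papers regard the problem as open, and we do not use it. We do not settle the conjectures for arbitrary Alexandrov spaces.

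As in \cite{pet16}, the task is to pass from local information on an incomplete geodesic space, here the regular part of $X$, to a global statement about its completion. Perelman's proof picks a point where $P$ deviates most from the foot point projection, and prolongs a geodesic of $S$ beyond the foot point. If the foot point is singular, no prolongation need exist. We replace this maximum principle by an average over a finite geodesic network in equilibrium, which avoids the singularities of $S$. Such networks exist in every compact nonnegatively curved Alexandrov space without boundary.

Section~\ref{sec:start} isolates the three properties of $X$ that we need. Section~\ref{sec:aux} constructs the networks and proves their rigidity. Section~\ref{sec:proof} derives the Theorem from the three properties, and Section~\ref{sec:tame} verifies them.

\section{Conventions and reformulation}\label{sec:start}

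A \emph{geodesic} is a locally shortest curve of constant speed. A shortest path is denoted by $[pq]$, its direction at $p$ by $\dir pq$, and we set $\log_pq=|pq|\cdot\dir pq$. The inverse map $\exp_p$ is short on its domain. A set is \emph{convex} if it contains all shortest paths between its points. A point is \emph{regular} if its tangent cone is Euclidean. If a shortest path contains a regular point, then all its interior points are regular \cite{pet98}.

We use the standard theory from \cite{akp,bgp,pet07}, together with the following three results.

\begin{itemize}
\item \emph{Stability} \cite{per91,kap}. If compact Alexandrov spaces of dimension $k$ and curvature $\ge0$ converge to a $k$-dimensional space, then they are eventually homeomorphic to it. Having empty boundary is a topological property.
\item \emph{Liouville's theorem} \cite{klp,bms}. On an Alexandrov space without boundary, almost every tangent vector generates a geodesic defined on $\RR$. The geodesic flow $\phi_t$ preserves the Liouville measure.
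\item \emph{Quasigeodesics} \cite[Section 5 and Appendix]{pet07}. In an Alexandrov space without boundary, an infinite quasigeodesic starts in every direction, and every shortest path extends to one. These are unit-speed curves along which every $\lambda$-concave function is $\lambda$-concave.
\end{itemize}

If a closed geodesic subspace $Z$ of an Alexandrov space $Y$ has full dimension and no boundary, then $Z=Y$. Indeed, induction on dimension gives $\Sigma_zZ=\Sigma_zY$ for all $z\in Z$, so no $z$ is nearest to a point outside $Z$.

The Theorem is trivial if $S$ is a point or $S=X$. So we assume
\[0<k:=\dim S<\dim X.\]
At a regular point $p$ of $S$ the splitting theorem gives $T_pX=T_pS\times N_p$, where $T_pS=\RR^k$ and $N_p$ is a cone. The point $p$ may be singular in $X$.

\parbf{An observation.}
Let $c\colon[0,\ell]\to X$ be a unit-speed curve with the same initial vector as a shortest path $[pz]$ of length $\ell$. Then
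\begin{equation}\label{eq:obs}
\text{if $t\mapsto|z\,c(t)|^2-t^2$ is concave, then $c(\ell)=z$.}
\end{equation}
Indeed, at $t=0$ this function equals $\ell^2$ and has slope at most $-2\ell$. Applying this to quasigeodesics of $S$, we see that
\begin{equation}\label{eq:tangent}
\text{a shortest path of $X$ which starts tangent to $S$ lies in $S$.}
\end{equation}

\parbf{Edges.}
An \emph{edge} is a shortest path between distinct regular points of $S$ which lies in the interior of a longer shortest path of $S$. It is the only shortest path between its ends, so we regard sets of edges as symmetric subsets of $S\times S$. Finitely many edges at $p$ \emph{surround} $p$ if their directions lie in no closed half-space of $T_pS$.

\parbf{Reformulation.}
Call a nonnegatively curved Alexandrov space $X$ \emph{tame} if it has the following properties.

\begin{itemize}
\item[(A)] The set $X_\reg$ of regular points is open and is locally isometric to a smooth Riemannian manifold.
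\item[(B)] If $[xz]$ has regular interior, then $\dir xz$ is a regular point of the cone $T_xX$.
\item[(C)] For every compact convex $S$ without boundary and every edge $\gamma\colon[0,\ell]\to S$, there are isometries of cones $T_t\colon N_{\gamma(0)}\to N_{\gamma(t)}$, with $T_0=\mathrm{id}$, such that the following holds. For each compact set $O$ of regular unit vectors in $N_{\gamma(0)}$ there is $\varepsilon>0$ for which the maps
\[
F_v(t,s)=\exp_{\gamma(t)}(s\cdot T_tv),\qquad v\in O,
\]
are defined and continuous on $[0,\ell]\times[0,\varepsilon]$. For $s>0$ they are smooth maps to $X_\reg$ with $\partial_tF_v\perp\partial_sF_v$, and the operators $R(\cdot,\partial_sF_v)\partial_sF_v$ are uniformly bounded. As $s\to0$,
\[|\partial_tF_v|\to1\qquad\text{and}\qquad|\nabla_s\partial_tF_v|\to0.\]
\end{itemize}

It suffices to prove that the conclusions of the Theorem hold in tame spaces, and that the spaces listed in the Theorem are tame.

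\section{Auxiliary statements}\label{sec:aux}

Tameness is not used in this section.

\begin{lem}\label{lem:edges}
Almost every pair of points of $S$ is joined by an edge. A Borel set of edges $[pq]$ is null in $S\times S$ if and only if the vectors $\log_pq$ form a null set for the Liouville measure.
\end{lem}

\begin{proof}
Half the squared distance to the diagonal is $1$-concave on $S\times S$. Its gradient flow for time $\tau$ is therefore $e^\tau$-Lipschitz. For any shortest path $\gamma\colon[-1,1]\to S$ the flow sends $(\gamma(-e^{-\tau}),\gamma(e^{-\tau}))$ to $(\gamma(-1),\gamma(1))$. Hence pairs of the first kind occupy at least the fraction $e^{-2k\tau}$ of the volume. Letting $\tau\to0$ proves the first claim.

The ``if'' part of the second claim holds because $\exp_p$ is short. For the converse, suppose $[pq]$ extends by $\eta$ at both ends to a shortest path $[ab]$. Let $q'$ be close to $q$, and let $\psi$ be the angle between $[pq]$ and $[pq']$. Hinge comparison at $q$ and at $p$ gives
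\[
|pq'|+|q'b|\le|pb|+C|qq'|^2,\qquad |aq'|\le|ap|+|pq'|-c\,\psi^2,
\]
where $C,c>0$ depend on $\eta$ and $|pq|$. Since $|ab|\le|aq'|+|q'b|$, we get $c\,\psi^2\le C|qq'|^2$. Thus $\log_p$ is locally Lipschitz on the set of such $q$. Now let $\eta\to0$ and apply Fubini's theorem.
\end{proof}

Call a Borel set $\cE$ of edges \emph{full} if it has full measure. Given a finite set $A$ of regular points of $S$, let $A_0=A$. Let $A_{j+1}$ consist of $A_j$ and all points surrounded by edges of $\cE$ that lead to $A_j$. We call $\bigcup_jA_j$ the \emph{$\cE$-hull} of $A$. It is an analytic set, hence measurable.

\begin{lem}\label{lem:hull}
There are $m$ and a nonempty open set $U\subset S^m$ such that, for every full $\cE$ and almost every $A\in U$, the $\cE$-hull of $A$ has full measure.
\end{lem}

\begin{proof}
By stability, there is $\delta>0$ such that any $\delta$-dense closed geodesic subspace of $S$ of dimension $k$ has no boundary, and so equals $S$.

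Take a finite $\delta$-net of regular points. For each point of the net choose $k+1$ points whose pairwise comparison angles at it exceed $\pi/2$. These inequalities define $U$. Any $k+1$ vectors in $\RR^k$ with pairwise obtuse angles lie in no closed half-space. So for almost every $A\in U$ the hull $H$ contains almost all points near the net. The support $Z$ of the volume restricted to $H$ is therefore $\delta$-dense and $k$-dimensional.

For a regular point $z$, put
\[L_z=\{\log_zx: x\in H,\ [zx]\in\cE\}\subset T_zS.\]
Since $\exp_z$ is short, $\log_zx$ is a Lebesgue density point of $L_z$ for almost all $(z,x)\in S\times H$.

Let $z$ be the midpoint of an edge $[xy]$. For fixed $x$, the point $y$ is a $2$-Lipschitz function of $z$, so the map $(x,y)\mapsto(z,x)$ pulls null sets back to null sets. Hence, for almost all $(x,y)\in H\times H$, the opposite vectors $\log_zx$ and $\log_zy$ are both density points of $L_z$. Then $L_z$ lies in no closed half-space. By compactness of the unit sphere, the same holds for a finite subset of $L_z$, so $z\in H$.

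The same null set property shows that almost all of these midpoints lie in $Z$. Passing to limits, any two points of $Z$ have a midpoint in $Z$. Thus $Z$ is geodesic, and $Z=S$.

So $H$ has positive measure in every ball. For almost every $z$ the directions of $L_z$ are then dense in $\Sigma_zS$, and $z\in H$.
\end{proof}

For a vector field $V$ and an edge $e=[pq]$, set
\[
\delta_eV=\ip{V(p)}{\dir pq}+\ip{V(q)}{\dir qp}.
\]
This is the rate at which $V$ shortens $e$.

\begin{lem}\label{lem:monotone}
Let $\cE$ be full. Let $V$ be a vector field, not assumed measurable, defined on a set of full measure. Suppose $\delta_eV\ge0$ for all $e\in\cE$ with ends in this set. Then $V$ is measurable and $\delta_eV=0$ for almost all $e$.
\end{lem}

\begin{proof}
First let $V$ be measurable, and assume only that $\delta_eV\ge0$ for almost all $e$. Put $g(w)=\ip{V(p)}w$ for $w\in T_pS$. Short arcs of an infinite geodesic through a regular point are edges. By Lemma~\ref{lem:edges} and Fubini's theorem, $t\mapsto g(\phi_tw)$ is essentially nonincreasing for almost every $w$. The flow preserves the finite measure of $\{|w|\le r\}$, so integrating $\arctan g$ shows that these functions are essentially constant. Hence $\delta_eV=0$ for almost all $e$.

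In the general case, let $Q$ be the set of points in the domain of $V$ that are joined to almost every point by edges of $\cE$. Each $q\in Q$ defines a bounded measurable function
\[p\mapsto\bigl(\dir pq,\ \ip{V(q)}{\dir qp}\bigr).\]
Choose points $q_j\in Q$ whose functions are dense in this family in the $L^1$-norm. Let $W(p)$ be the shortest vector such that
\[
\ip{W(p)}{\dir pq}+\ip{V(q)}{\dir qp}\ge0
\]
for all $q=q_j$. It exists for almost all $p$, because $V(p)$ is a candidate, and $W$ is measurable. By density, for every $q\in Q$ this inequality holds for almost all $p$.

Next let $W'(q)$ be the shortest vector such that
\[
\ip{W(p)}{\dir pq}+\ip{W'(q)}{\dir qp}\ge0
\]
for almost all $p$. Now $V(q)$ is a candidate, and $W'$ is measurable. The first case applies to $W+W'$ and shows that the last inequality is an equality for almost all pairs. Subtracting, we get for almost every $q$ that
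\[\ip{V(q)-W'(q)}{\dir qp}\ge0\quad\text{for almost all }p.\]
These directions are dense, so $V=W'$ almost everywhere. The first case now applies to $V$.
\end{proof}

A \emph{frame} is a finite graph made of edges, with weights $\omega_e\ge0$ and an ordering of its vertices, such that
\begin{itemize}
\item $\sum_q\omega_{[pq]}\cdot\dir pq=0$ at every vertex $p$;
\item every vertex is surrounded either by edges of positive weight, or by edges leading to earlier vertices.
\end{itemize}
Edges may cross. A connected component of a frame is a frame.

\begin{prop}\label{prop:frame}
There is a set $H\subset S$ of full measure such that every edge with ends in $H$ belongs to a frame.
\end{prop}

The proof uses the duality between equilibrium stresses and monotone motions, familiar from the theory of tensegrities \cite{rothw}.

\begin{proof}
Let $\cK$ be the space of measurable fields $Z$ with $\delta_eZ=0$ for almost all $e$, taken modulo null sets. We claim $\dim\cK\le km$. Given finitely many such fields, apply Lemma~\ref{lem:hull} to a full set of edges on which all their $\delta_e$ vanish. A linear combination that vanishes on $A$ then vanishes on its hull, which proves the claim.

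Fix representatives of a basis of $\cK$, and a full $\cE$ on which all their $\delta_e$ vanish. Let $Q$ be the set of points joined to almost every point by edges of $\cE$. Choose a finite $A\subset Q$ whose hull $H$ has full measure. Surround each point of $A$ by finitely many edges of $\cE$ leading to $H\cap Q$. Call these edges \emph{basic}, and let $B\supset A$ be the set of their ends.

Fix a basic edge $e_0$. We claim that there is a finite relation $\sum\omega_e\delta_e=0$ with $\omega_e\ge0$ and $\omega_{e_0}>0$, among edges of $\cE$ with ends in $H$.

Suppose not. By Farkas' lemma, for each finite set $\mathcal F\ni e_0$ of such edges there is a field $V_{\mathcal F}$ with
\[\delta_eV_{\mathcal F}\ge0\ \text{ for }e\in\mathcal F,\qquad\delta_{e_0}V_{\mathcal F}>0.\]
Its restriction to $B$ is not in $\cK|_B$. After subtracting an element of $\cK$ and rescaling, we may assume that this restriction is a unit vector orthogonal to $\cK|_B$.

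Induction on the steps of the hull shows that each $p\in H$ has a constant $C_p$ with $|V_{\mathcal F}(p)|\le C_p$ for all sufficiently large $\mathcal F$. Take the pointwise limit along a cofinal ultrafilter on the sets $\mathcal F$. We get a field $V$ on $H$ which satisfies the hypothesis of Lemma~\ref{lem:monotone}, and $V|_B$ is still a unit vector orthogonal to $\cK|_B$.

By that lemma, $V=Z$ almost everywhere for some $Z\in\cK$. For $b\in B$ and almost all $p$,
\[\ip{V(b)-Z(b)}{\dir bp}=\delta_{[bp]}V-\delta_{[bp]}Z\ge0.\]
Hence $V|_B=Z|_B$, a contradiction.

Add up these relations over all basic edges. This gives a weighted graph in equilibrium in which the points of $A$ are surrounded by edges of positive weight. Adjoin the given edge, with weight zero if it is new. Then surround each vertex in $A_{j+1}\setminus A_j$ by edges leading to $A_j$, giving new edges weight zero, and repeat for the new vertices. The process terminates. Ordering the vertices by the step at which they enter the hull gives a frame.
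\end{proof}

\begin{key}\label{lem:key}
Suppose that each vertex $p$ of a frame carries a probability space $O_p$, and each edge $e=[pq]$, with a chosen orientation, carries an isomorphism of probability spaces $T_e\colon O_p\to O_q$. For $w\in O_p$ let $\alpha_w\colon[0,\varepsilon]\to S$ be a $1$-Lipschitz curve starting at $p$ and depending measurably on $w$. Assume that
\[
|\alpha_w(s')\,\alpha_{T_ew}(s)|^2\le|pq|^2+(s-s')^2
\]
for all $e=[pq]$, $w\in O_p$ and $s,s'$. Then almost all the curves $\alpha_w$ are constant.
\end{key}

\begin{proof}
For an edge taken with the reverse orientation we use $T_e^{-1}$. The constants $C$ below depend only on the frame. By iteration, it suffices to treat $\varepsilon$ smaller than a constant depending on the frame.

For $w\in O_p$ choose $V(w,s)=\log_p\alpha_w(s)$ measurably. Its norm is $1$-Lipschitz in $s$ and vanishes at $s=0$. Put
\[D(s)^2=\sum_p\int_{O_p}|V(w,s)|^2\,dw.\]

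Extend $e=[pq]$ at both ends to a shortest path $[ab]$. If $u=\log_pp'$, then hinge comparison gives
\[|ap'|\le|ap|+\ip u{\dir pq}+C|u|^2,\]
and there is a similar bound for $|bq'|$. Combine these with $|p'q'|\ge|ab|-|ap'|-|bq'|$ and the hypothesis. We obtain
\begin{multline}\label{eq:edge}
\ip{V(w,s')}{\dir pq}+\ip{V(T_ew,s)}{\dir qp}\\
\ge-C\bigl(|V(w,s)|^2+|V(T_ew,s)|^2+(s-s')^2\bigr).
\end{multline}
Denote the left side at $s'=s$ by $\delta_e(w,s)$. Since the weights are in equilibrium and the maps $T_e$ preserve measure,
\[\sum_e\omega_e\int\delta_e(w,s)\,dw=0.\]
By \eqref{eq:edge}, the negative parts of the $\delta_e$ have integrals at most $CD(s)^2$. Therefore
\begin{equation}\label{eq:L1}
\int|\delta_e(w,s)|\,dw\le CD(s)^2\qquad\text{whenever }\omega_e>0.
\end{equation}

Let $p$ be surrounded by edges of positive weight. Summing over these edges, set
\[\Lambda(w,s)=\sum_e\bigl(|\delta_e(w,s)|+|V(w,s)|^2+|V(T_ew,s)|^2\bigr).\]
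Subtracting $\delta_e(w,s)$ from \eqref{eq:edge} bounds $\ip{V(w,s')-V(w,s)}{\dir pq}$ from below for each of them. As they surround $p$,
\begin{equation}\label{eq:osc}
|V(w,s')-V(w,s)|\le C\bigl(\Lambda(w,s)+(s-s')^2\bigr).
\end{equation}
We claim that
\begin{equation}\label{eq:int}
|V(w,r)|\le C\int_0^r\sqrt{\Lambda(w,s)}\,ds.
\end{equation}
Fix $w$. Call a closed interval $I$ \emph{light} if $\Lambda\le|I|^2$ at some point of $I$. By \eqref{eq:osc}, the oscillation of $V$ on a light interval is at most $C|I|^2$. The interval $[0,r]$ is light because $\Lambda(w,0)=0$. Bisect it, bisect the light halves, and continue for $j$ rounds. The remaining light intervals have length $2^{-j}r$ and contribute at most $C\,2^{-j}r^2$ in total. Every other interval $I$ of the partition has a light parent, so it contributes at most $C|I|^2\le C\int_I\sqrt\Lambda$. Letting $j\to\infty$ proves \eqref{eq:int}.

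By \eqref{eq:L1}, \eqref{eq:int} and Minkowski's inequality,
\begin{equation}\label{eq:L2}
\|V(\cdot,r)\|_{L^2(O_p)}\le C\int_0^rD(s)\,ds.
\end{equation}

Now let $p$ be surrounded by edges leading to earlier vertices. Applying \eqref{eq:edge} with $s=s'=r$ to these edges gives
\[|V(w,r)|\le C\sum_e|V(T_ew,r)|+C\varepsilon|V(w,r)|.\]
For small $\varepsilon$ the last term can be absorbed. By induction, \eqref{eq:L2} holds at all vertices. So $D(r)\le C\int_0^rD$, and $D\equiv0$ by Gronwall's inequality.
\end{proof}

The last lemma is a form of the equality case in the inequality of Lang and Schroeder \cite{ls}.

\begin{lem}\label{lem:line}
Suppose $P$ maps shortest paths $[xx_j]$ isometrically onto edges that surround $P(x)$. Then each $\dir x{x_j}$ lies on a line through the origin of $T_xX$.
\end{lem}

\begin{proof}
Let $\eta_j=\dir x{x_j}$, and let $\xi_j$ be the directions of the edges. Choose $\lambda_j>0$ with $\sum\lambda_j\xi_j=0$. Since $P$ is short, $\ip{\eta_i}{\eta_j}\le\ip{\xi_i}{\xi_j}$.

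The functions $\ip\cdot w$ on $T_xX$ are convex and positively homogeneous. Taking successive midpoints and rescaling, we find $u\in T_xX$ with
\[\ip uw\le\sum_{j\ne1}\lambda_j\ip{\eta_j}w\qquad\text{for all }w.\]
This gives $\ip u{\eta_1}\le-\lambda_1$. Applied twice, it gives $|u|^2\le|\sum_{j\ne1}\lambda_j\xi_j|^2=\lambda_1^2$. So $u$ is opposite to $\eta_1$. The same argument works for every $j$.
\end{proof}

\section{The proof}\label{sec:proof}

In this section $X$ is tame.

\parbf{Berger's lemma.}
We use it in the following form. Let $J''+RJ=0$ on $[0,\varepsilon]$, where $0\le R\le C$, $|J(0)|=1$ and $J'(0)=0$. If $\varepsilon$ is small in terms of $C$, then $|J|\le1$; and if $|J|\equiv1$, then $J'\equiv0$. Indeed, $J'=\mathsf AJ$, where $\mathsf A'+\mathsf A^2+R=0$ and $\mathsf A(0)=0$. The operator $\mathsf A$ is symmetric and nonpositive.

\parbf{Flat strips.}
A \emph{flat strip} of height $b$ over a unit-speed geodesic $\gamma\colon[0,\ell]\to S$ is a short map $F\colon[0,\ell]\times[0,b]\to X$ such that
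\[F(t,0)=P(F(t,s))=\gamma(t),\]
and such that for $0<s<b$ it is a totally geodesic isometric immersion into $X_\reg$. Its \emph{top} is the curve $F(\cdot,b)$.

For a unit vector $v\in N_p$, let $\beta_v$ be the geodesic with initial vector $v$. Let $b(v)$ be the supremum of the numbers $b$ for which $\beta_v$ is defined on $[0,b)$ and is regular on $(0,b)$. Fix $H$ as in Proposition~\ref{prop:frame}.

\begin{prop}\label{prop:strip}
Let $\gamma=[p_0q_0]$ be an edge with ends in $H$, let $v\in N_{p_0}$ be a regular unit vector, and let $0<b\le b(v)$ be finite. Then there is a flat strip of height $b$ over $\gamma$ with sides $\beta_v$ and $\beta_{v'}$, where $v'\in N_{q_0}$ is a regular unit vector. If one point of its top is regular, then all are.
\end{prop}

\begin{proof}
Include $\gamma$ in a connected frame and orient the other edges. Condition (C) gives an isometry $T_e\colon N_p\to N_q$ for each edge $e=[pq]$. Their compositions along loops at $p_0$ form a group $\Gamma$ of isometries of the cone $N_{p_0}$. Its closure $\bar\Gamma$ is compact.

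Let $O_{p_0}=\bar\Gamma\cdot v$, with its invariant probability measure. This is a compact set of regular unit vectors, the measure has full support, and every $\Gamma$-orbit in it is dense. Transport along the frame defines sets $O_p$ at all vertices, and the maps $T_e$ identify them as probability spaces.

Call $h>0$ \emph{good} if, for each edge $[pq]$ of the frame and each $w\in O_p$, there is a flat strip of height $h$ over $[pq]$ which agrees with $F_w$ for small $s$ and depends continuously on $w$. Its sides are $\beta_w$ and $\beta_{T_ew}$.

\emph{Small heights are good.} By (C) and Berger's lemma, the maps $F_w$ are short on rectangles of some common height $\varepsilon$. They depend continuously on $w$, since the exponential maps are short. The curves $\alpha_w=P\circ\beta_w$ satisfy the hypothesis of the Key Lemma. So almost all of them are constant, and by continuity all of them are.

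Thus $P\circ F_w(\cdot,s)$ is a $1$-Lipschitz curve that goes from $p$ to $q$ in time $|pq|$. It must be the edge $[pq]$. Hence $F_w(\cdot,s)$ is a unit-speed shortest path. The equality case of Berger's lemma gives $\nabla_s\partial_tF_w=0$. Both families of coordinate curves are geodesics, so $F_w$ is a flat strip.

\emph{Tops at a good height $h$.} Let $x=\beta_w(h)$ with $w\in O_p$. The tops that end at $x$ are shortest paths, and $P$ maps them isometrically onto the edges at $p$. These edges surround $p$. By Lemma~\ref{lem:line} and the splitting theorem, the direction of each such top is carried to the origin by a translation of $T_xX$.

If a top contains a regular point, then its interior is regular. By (B) its direction at $x$ is a regular point of $T_xX$, and therefore $x$ is regular. So a top with one regular point is entirely regular.

\emph{A good height $h<b(v)$ can be increased.} The set of $w\in O_{p_0}$ for which $\beta_w(h)$ is regular is open and contains $v$. By the previous step it is $\Gamma$-invariant, so it is all of $O_{p_0}$. Since the frame is connected, all the tops are regular. They form a compact subset of $X_\reg$.

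We can therefore prolong all the geodesics $F_w(t,\cdot)$ by a common length $\varepsilon$ inside a compact subset of $X_\reg$. At $s=h$ we have $|\partial_tF_w|=1$ and $\nabla_s\partial_tF_w=0$. By Berger's lemma the extended maps are short if $\varepsilon$ is small. Repeat the first step with $\alpha_w(s)=P(\beta_w(h+s))$. It shows that $h+\varepsilon$ is good.

Finally, the strips are short, so a finite increasing limit of good heights is good. Hence $b$ is good.
\end{proof}

\begin{proof}[Proof of the Theorem for tame spaces]
By Liouville's theorem, for almost all $y\in H$ and almost all $\xi\in T_yS$ the following holds: $\xi\ne0$, the unit-speed geodesic $\gamma$ in the direction of $\xi$ is defined on $\RR$, and $\gamma(t)\in H$ for almost all $t$. Fix such a point $y$, and call these vectors $\xi$ generic.

Since $\exp_y$ is short, almost every $x\in X$ is regular and satisfies
\[\log_yx=(\xi,v)\in T_yS\times N_y\]
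with $\xi$ generic and $v\ne0$. Fix such an $x$. By (B), the vector $\hat v=v/|v|$ is regular.

Put $b=\min\{|v|,b(\hat v)\}$ and $\tau_0=b/|v|$. Divide an initial arc of $\gamma$, of length at least $|\xi|$, into edges with ends in $H$. Apply Proposition~\ref{prop:strip} to them in turn, starting with $\hat v$. The strips join along their sides to form a short map $F$. Its horizontal lines are geodesics, since $P$ maps them onto $\gamma$ preserving length. So the pieces fit smoothly, and $F$ is a flat strip of height $b$.

Consider its diagonal
\[c(\tau)=F(\tau|\xi|,\tau|v|),\qquad0\le\tau\le\tau_0.\]
We claim that its initial vector is $(\xi,v)$. For small $\eta>0$ and small $\tau$, shortness of $F$ and of $P$ gives
\[
|c(\tau)\,\beta_{\hat v}(\tau|v|)|\le\tau|\xi|,\qquad
|c(\tau)\,\gamma(-\eta)|\ge\eta+\tau|\xi|.
\]
So any partial limit $u$ of $\frac1\tau\log_yc(\tau)$ lies within $|\xi|$ of $(0,v)$ and satisfies $\ip u\xi\ge|\xi|^2$. This forces $u=(\xi,v)$.

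The curve $c$ is a geodesic on $(0,\tau_0)$. By \eqref{eq:obs}, $c(\tau_0)$ is the point of $[yx]$ at distance $\tau_0|yx|$ from $y$. This point is regular and lies on the top of $F$. Hence the whole top is regular. In particular $F(0,b)$ is regular, so $b<b(\hat v)$. Therefore $b=|v|$ and
\[x=F(|\xi|,|v|).\]

It follows that $P(x)=\gamma(|\xi|)$, that $|xP(x)|\le|v|$, and that $|P(x)y|\le|\xi|$. Thus
\[|xy|^2=|v|^2+|\xi|^2\ge|xP(x)|^2+|P(x)y|^2.\]
By continuity the resulting inequality holds for all $x\in X$ and $y\in S$. In particular, $P(x)$ is a nearest point of $S$ to $x$.

For the opposite inequality, extend $[yP(x)]$ beyond $P(x)$ as a quasigeodesic of $S$. Along it the squared distance to $x$ is $2$-concave and has an interior minimum at $P(x)$. Hence $|xy|^2\le|xP(x)|^2+|P(x)y|^2$. This proves the identity.

Return to the pair $x,y$ fixed above. The identity forces $|P(x)y|=|\xi|$. So the point $x'=F(0,|v|)$ satisfies
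\[P(x')=y\qquad\text{and}\qquad|xx'|\le|P(x)y|.\]
Such pairs are dense and $X$ is proper, so a point $x'$ with these properties exists for all $x$ and $y$. That is, $P$ is a submetry.

Finally, the tangent planes of $F$ have zero curvature, and their base points accumulate at $x$. The points $x$ in question are dense, and curvature is continuous on $X_\reg$. Hence there is a plane of zero curvature at every regular point.
\end{proof}

\section{Checking tameness}\label{sec:tame}

\parbf{Polyhedral spaces.}
Each point has a neighborhood isometric to a neighborhood of the origin in its tangent cone. This gives (A) and (B). Near a point $p$ of an edge, the space is identified with $\RR^k\times N_p$, and by \eqref{eq:tangent} the set $S$ corresponds to $\RR^k\times\{0\}$. Define $T_t$ by translating in these charts. The maps $F_v$ are then flat rectangles, with $s>0$ mapped into the flat manifold $X_\reg$. This gives (C).

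\parbf{Orbit spaces and leaf spaces.}
Let $\pi\colon M\to X$ be the projection, and let $\mathcal H_m$ be the normal space to the fiber at $m$. We use the following standard consequences of the slice theorem; see \cite{kl,mr}.

\begin{itemize}
\item[(i)] The differential $d_m\pi$ is the orthogonal projection to $\mathcal H_m$, followed by a norm-preserving homogeneous submetry $\mathcal H_m\to T_{\pi(m)}X$. This submetry splits off every line factor of $T_{\pi(m)}X$.
\item[(ii)] For small $w\in\mathcal H_m$, the curve $\pi(\exp(tw))$, $0\le t\le1$, is a shortest path with initial vector $d\pi(w)$. Its end is regular if and only if $d\pi(w)$ is a regular point of the tangent cone.
\item[(iii)] Over each stratum of $X$, and in particular over the open set $X_\reg$, the map $\pi$ is a smooth Riemannian submersion. The interior of a shortest path lies in one stratum. The smallness in (ii) is locally uniform over a stratum.
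\item[(iv)] Every vector tangent to a fiber extends to a smooth field tangent to all fibers.
\end{itemize}

Properties (A) and (B) follow from (ii) and (iii). To prove (C), let $\tilde\gamma$ be a horizontal lift of an edge $\gamma$, and put $e=\tilde\gamma'$. By (iii), the spaces $\mathcal H_t=\mathcal H_{\tilde\gamma(t)}$ form a smooth bundle. Call a section $w(t)$ of it \emph{normally parallel} if $w'(t)\perp\mathcal H_t$.

\parbf{The isometries $T_t$.}
We show that $d\pi(w(0))\mapsto d\pi(w(t))$, for normally parallel $w$, is a well defined isometry of tangent cones that preserves the tangent spaces of $S$.

Consider the Jacobi field
\[I_w(t)=\partial_r|_{r=0}\exp\bigl(t\,(e(0)+rw(0))\bigr).\]
For any normally parallel $u$, the function $\ip{I_w}u$ has value $0$ and derivative $\ip wu$ at $t=0$. Its second derivative there is $2\ip{w}{u'}=0$. So the $\mathcal H_t$-component of $I_w(t)$ is $t\,w(t)+O(t^3)$, and hence
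\begin{equation}\label{eq:par}
\operatorname{dist}\bigl(\tfrac1t\,d\pi(I_w(t)),\,d\pi(w(t))\bigr)=O(t^2).
\end{equation}
For small $t>0$, the vector $d\pi(I_w(t))$ is the initial vector of the curve
\[r\mapsto\exp_{\gamma(0)}\bigl(t\,d\pi(e(0)+rw(0))\bigr).\]
By (i) it depends only on $d\pi(w(0))$. By \eqref{eq:tangent} it is tangent to $S$ if $d\pi(w(0))$ is.

Given normally parallel $u$ and $w$, let $f(t)=\operatorname{dist}(d\pi(u(t)),d\pi(w(t)))$. By (i), there is a normally parallel $\bar w$ with $d\pi(\bar w(0))=d\pi(w(0))$ and $|u-\bar w|=f(0)$. Applying \eqref{eq:par} to $w$ and $\bar w$ gives $f(t)\le f(0)+O(t^2)$. The argument works from any point of $\gamma$, in both directions, with uniform constants. So $f$ is constant.

In the same way, $\operatorname{dist}(d\pi(u(t)),T_{\gamma(t)}S)$ is constant; this time take $\bar w(0)$ nearest to $u(0)$ among the vectors that project into $T_{\gamma(0)}S$. This proves the claim. Restricting to the normal cones gives $T_t$.

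\parbf{The curvature bound.}
Let $O$ be as in (C). Consider the compact family of normally parallel fields $v(t)$ with $d\pi(v(0))\in O$, and put
\[\tilde F(t,s)=\exp(s\,v(t)),\qquad F=\pi\circ\tilde F.\]
By (ii) and (iii), there is a common $\varepsilon>0$ for which the maps $F$ are those in (C), and are smooth with values in $X_\reg$ for $0<s\le\varepsilon$. By the Gauss lemma, $\partial_tF\perp\partial_sF$.

Fix $t$. Let $L$ be the fiber through $\tilde\gamma(t)$, and let $\tilde\beta=\tilde F(t,\cdot)$. Following Wilking \cite{wil}, we extend the vertical spaces along $\tilde\beta$ smoothly to $s=0$.

Let $\mathcal W$ be the space of Jacobi fields that come from variations of $\tilde\beta$ through horizontal lifts of $\pi\circ\tilde\beta$. For $s>0$, evaluation at $s$ is an isomorphism from $\mathcal W$ to the vertical space $\mathcal V(s)$. All the lifts start perpendicular to $L$, so
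\[\ip{Y_1'}{Y_2}=\ip{Y_1}{Y_2'}\qquad\text{for }Y_1,Y_2\in\mathcal W.\]

Evaluation at $0$ maps $\mathcal W$ onto $T_{\tilde\gamma(t)}L$. To see this, extend a vector tangent to $L$ as in (iv), and take $Y\in\mathcal W$ equal to the extension at $\tilde\beta(s)$. Then $Y(0)$ is the image of $Y(s)$ under the differential of the nearest point projection to $L$. It tends to the given vector as $s\to0$.

Choose a basis $\{Y_i,Z_j\}$ of $\mathcal W$ such that the $Y_i(0)$ form a basis of $T_{\tilde\gamma(t)}L$ and $Z_j(0)=0$. The vectors $Z_j'(0)$ are independent and perpendicular to $L$. So the smooth fields $Y_i(s)$ and $Z_j(s)/s$ are independent on all of $[0,\varepsilon]$. They extend $\mathcal V(s)$ to $s=0$.

The space $\mathcal W$ is determined by the smooth submersion near $\tilde\beta(\varepsilon)$, so it depends continuously on $(t,v)$. Evaluation at $0$ has constant rank $\dim L$, so the basis can be chosen to be locally continuous in $(t,v)$. By compactness, the orthogonal projection $\Pi(s)$ onto $\mathcal V(s)$ has uniformly bounded covariant derivative.

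For a horizontal unit vector $u\perp\tilde\beta'$, O'Neill's formula reads
\[\sec_X(d\pi(u),\partial_sF)=\sec_M(u,\tilde\beta')+3\,|\Pi'u|^2.\]
This gives the curvature bound in (C).

\parbf{The initial conditions.}
Put $J=\partial_t\tilde F$. Then $J(0)=e$, and $J'(0)=v'(t)$ is tangent to $L$, so $J'(0)\in\mathcal V(0)$.

We also have $e\perp\mathcal V(0)$. Indeed, $e\perp L$. Moreover, all lifts of $\pi\circ\tilde\beta$ start perpendicular to the smooth normal field along $L$ that lifts $\gamma'(t)$. Differentiating this relation gives $Z_j'(0)\perp e$.

The horizontal lifts of $\partial_tF$ and $\nabla_s\partial_tF$ are
\[(1-\Pi)J\qquad\text{and}\qquad(1-\Pi)J'-\Pi'\Pi J.\]
As $s\to0$, they tend to $e$ and to $0$ respectively. This proves (C) and completes the proof of the Theorem.\qed

\section{Remarks}

\parbf{Holonomy.}
The group $\Gamma$ need not be closed, and no horizontal section over the frame need exist. For this reason the Key Lemma is stated for probability spaces of curves. The linear terms in \eqref{eq:edge} cancel only after averaging over an orbit of $\bar\Gamma$.

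\parbf{General Alexandrov spaces.}
Section~\ref{sec:aux} applies to the soul of any nonnegatively curved Alexandrov space, so the singularities of the soul itself are not an obstacle to this method. What is missing in general is the supply of short rectangles over the edges, which we got from Berger's lemma. If singular points are dense, the normal geodesics in one orbit of $\bar\Gamma$ are not known to exist for a common time.

\begin{thebibliography}{99}

\bibitem{akp} S. Alexander, V. Kapovitch, A. Petrunin, \textit{Alexandrov geometry: foundations}, arXiv:1903.08539.

\bibitem{bms} E. Bru\`e, A. Mondino, D. Semola, \textit{The metric measure boundary of spaces with Ricci curvature bounded below}, Geom. Funct. Anal. 33 (2023); arXiv:2205.10609.

\bibitem{bgp} Yu. Burago, M. Gromov, G. Perelman, \textit{A. D. Alexandrov spaces with curvature bounded below}, Russian Math. Surveys 47:2 (1992), 1--58.

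\bibitem{cdm} J. Cao, B. Dai, J. Mei, \textit{An extension of Perelman's soul theorem for singular spaces}, arXiv:0706.0565.

\bibitem{kap} V. Kapovitch, \textit{Perelman's stability theorem}, Surveys in Differential Geometry XI (2007), 103--136.

\bibitem{kl} V. Kapovitch, A. Lytchak, \textit{Structure of submetries}, Geom. Topol. 26 (2022); arXiv:2007.01325.

\bibitem{klp} V. Kapovitch, A. Lytchak, A. Petrunin, \textit{Metric-measure boundary and geodesic flow on Alexandrov spaces}, J. Eur. Math. Soc. 23 (2021); arXiv:1705.04767.

\bibitem{ls} U. Lang, V. Schroeder, \textit{Kirszbraun's theorem and metric spaces of bounded curvature}, Geom. Funct. Anal. 7 (1997), 535--560.

\bibitem{li} X. Li, \textit{Nonnegatively curved Alexandrov spaces with souls of codimension two}, Trans. Amer. Math. Soc. 367 (2015), 3901--3928.

\bibitem{lr} X. Li, X. Rong, \textit{Open Alexandrov spaces of nonnegative curvature}, arXiv:2311.15174.

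\bibitem{mr} R. Mendes, M. Radeschi, \textit{A slice theorem for singular Riemannian foliations, with applications}, Trans. Amer. Math. Soc. 371 (2019), 4931--4949.

\bibitem{per91} G. Perelman, \textit{Alexandrov's spaces with curvatures bounded from below II}, preprint, 1991.

\bibitem{per94} G. Perelman, \textit{Proof of the soul conjecture of Cheeger and Gromoll}, J. Differential Geom. 40 (1994), 209--212.

\bibitem{pet98} A. Petrunin, \textit{Parallel transportation for Alexandrov space with curvature bounded below}, Geom. Funct. Anal. 8 (1998), 123--148.

\bibitem{pet07} A. Petrunin, \textit{Semiconcave functions in Alexandrov's geometry}, Surveys in Differential Geometry XI (2007), 137--201.

\bibitem{pet16} A. Petrunin, \textit{A globalization for non-complete but geodesic spaces}, arXiv:1208.3155.

\bibitem{rw} X. Rong, Y. Wang, \textit{The Soul Conjecture in Alexandrov geometry in dimension 4}, arXiv:1802.04992.

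\bibitem{rothw} B. Roth, W. Whiteley, \textit{Tensegrity frameworks}, Trans. Amer. Math. Soc. 265 (1981), 419--446.

\bibitem{wil} B. Wilking, \textit{A duality theorem for Riemannian foliations in nonnegative sectional curvature}, Geom. Funct. Anal. 17 (2007), 1297--1320.

\bibitem{yam} T. Yamaguchi, \textit{Collapsing 4-manifolds under a lower curvature bound}, arXiv:1205.0323.

\end{thebibliography}
\end{document}
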